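\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{conj}{Tate Conjecture for twisted varieties}
\newtheorem*{main}{Main Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}
\title{Tate conjecture for tensor products of wild hypergeometric sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

The subject of this paper is the Tate conjecture for tensor products of hypergeometric sheaves with wild ramification. Let $k=\mathbf F_q$ have characteristic $p$, and put $\Lambda=\bar{\mathbf Q}_l$ with $l\ne p$. A \emph{twisted variety} over a finitely generated field is a smooth variety $X$ together with a rank one local system $\cL$ of finite order. Cohomology is taken over the algebraic closure.

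A linear form $H^{2j}_c(X,\cL)\to\Lambda(-j)$ is a \emph{Tate form} if it is invariant under an open subgroup of the Galois group. It is \emph{algebraic} if it is a linear combination of integrals over $j$-dimensional subvarieties of the cyclic covering which trivializes $\cL$. In its homological form [J], the Tate conjecture reads as follows.

\begin{conj}
Every Tate form is algebraic.
\end{conj}

Let $n>m\ge0$ and $n\geq 2$. Take $c\in k^\times$ and characters $\chi_1,\dots,\chi_n,\rho_1,\dots,\rho_m$ of $k^\times$ with $\chi_i\ne\rho_j$. Such a collection $D$ defines a twisted variety over $k(t)$:
$$
x_1\cdots x_n=ct\,y_1\cdots y_m,\qquad
\cL_D=\psi\Bigl(\sum x_i+\sum y_j\Bigr)\prod\chi_i(x_i)\prod\rho_j^{-1}(y_j).
$$
Here $x_i,y_j\neq0$ and $\psi$ is a non-trivial additive character. The cohomology $V(D)=H_c^{n+m-1}$ is the generic fibre of a hypergeometric sheaf of rank $n$, wildly ramified at infinity.

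Terasoma [T] showed that an isomorphism between two hypergeometric sheaves comes from an algebraic correspondence and a Tate cycle of a Fermat--Artin--Schreier motif. Such Tate cycles are algebraic by the recent preprint [O] and Milne's theorem [M]. A product of three or more hypergeometric varieties carries further Tate forms, which do not come from isomorphisms. The first of them is the determinant of $V(D)$, and we construct a cycle for it.

We call $D$ \emph{classical} if the identity component of the geometric monodromy group is $SL_n$, or $Sp_n$, or $SO_n$ with $n=7$ or $n\ge9$. Katz's results, recalled in Section 2, show that this is the usual situation.

\begin{main}[Theorem 2 in Section 7]
Let $D_1,\dots,D_r$ be classical, with repetitions allowed, and let $A$ be an abelian variety over $k$. Then every Tate form on
$$V(D_1)\otimes\cdots\otimes V(D_r)\otimes H^*(A)$$
is algebraic.
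\end{main}

In particular, for odd $p$ the Tate conjecture holds in every degree for all products over $k(t)$ of the Kloosterman varieties
$$
K_{n}(ct):\qquad y^p-y=x_1+\cdots+x_n,\qquad x_1\cdots x_n=ct .
$$
The same cycle gives a result over finite fields, with no exceptional fibres.

\begin{main}[Theorem 3 in Section 7]
Let $n\ge3$ be odd and $a\in k^\times$. Consider the twisted variety
$$
\begin{array}{lll}
x_1\cdots x_n=a,&\psi(x_1+\cdots+x_n)&(p=2),\\
x_1\cdots x_n=a(1-x_1)\neq0,&\rho(1-x_1)\psi(x_2+\cdots+x_n)&(p\ne2),
\end{array}
$$
where $\rho$ is the quadratic character. Its Tate forms make up one line, and they are algebraic. In characteristic $2$, the Tate conjecture holds for $K_n(a)$ for all $n$ and all $a$.
\end{main}

Three things have to be done.
\begin{enumerate}
\item Find a subvariety of half dimension in the $n$-th power of the hypergeometric variety on which the local system is trivial.
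\item Show that the integral over it is non-zero and alternating.
\item Show that determinants and dualities account for all monodromy invariants.
\end{enumerate}
For (1), we regard points of the hypergeometric variety as modifications of a free $k[z^{\pm}]$-module. The subvariety is then an open set in a flag variety. For (2), we prove that degenerate modifications contribute nothing to cohomology, and apply Springer theory. Steps (1) and (2) hold for every $D$ and every $p$.

The idea behind (1) and (2) is that hypergeometric sheaves are Hecke eigenvalues. This is due to Heinloth, Ng\^o and Yun [HNY] for Kloosterman sheaves and to Kamgarpour and Yi [KY] in general. Proposition 4.2 is a version of their rigidity and cleanness statements, which we prove directly in coordinates suited to cycles. The use of Springer theory for Hecke operators goes back to Laumon [L]. Products of periodic bidiagonal matrices were studied by Lam and Pylyavskyy [LP]. Cycles for determinants in the cohomology of cyclic coverings of curves were found by Schoen [S]. The use of Hecke-type cycles together with Frobenius to produce Tate cycles on closed fibres has a model in the work of Xiao and Zhu [XZ].

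The results fall short of the Tate conjecture for all hypergeometric sheaves. We do not treat the sheaves in several variables considered in [T], and Theorem 2 omits non-classical monodromy. The preprint [O] is used only in the last step of Theorem 2. It is not needed for Theorem 3 or for the Kloosterman varieties.

The paper is arranged as follows. Section 1 fixes notation. In Section 2 we recall hypergeometric sheaves and rewrite them as $(n-1)$-dimensional integrals. Section 3 introduces the modifications, and Section 4 proves the vanishing lemma. The determinant cycle is constructed in Section 5. Section 6 lists the monodromy invariants, and Section 7 proves the main theorems.

\section{Notations}

For a function $f$, the Artin--Schreier and Kummer sheaves are written $\psi(f)$ and $\chi(f)$, and their tensor products are written as products. Tate twists are omitted when they are clear.

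For $b\in k^\times$ and $\chi\ne1$, the space $H^1_c(\Gm,\psi(bs)\chi(s))$ has dimension one. It is a direct summand of $H^1(C)$, where $C$ is the smooth projective model of $y^q-y=x^{q-1}$. A tensor product of $e\geq0$ such spaces is called a \emph{Gauss space}. It is a direct summand of $H^e(C^e)$. We put $g(\chi)=H^1_c(\Gm,\psi(s)\chi(s))$.

The following operations preserve algebraic forms.
\begin{enumerate}
\item[(a)] Tensor product of forms.
\item[(b)] Restriction to an open set, and extension from an open set by taking closures of cycles.
\item[(c)] Composition of a form on $H_c^*(X,\cL)\otimes H^*(B)$ with an algebraic correspondence $H^*(B')\to H^*(B)$, where $B$ and $B'$ are smooth and projective.
\end{enumerate}
By (b), it does not matter whether a Gauss space is realized on $\Gm^e$ or on $C^e$. A form $\beta$ is \emph{algebraic up to a Gauss space} if $\beta\otimes\gamma$ is algebraic for a non-zero form $\gamma$ on some Gauss space.

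\begin{lem}\label{equiv}
Let $H=\Gm$ or $\mathbf G_a$ act on $X$ by $\alpha:H\times X\to X$. Suppose that $\alpha^*\cL\simeq\mathcal K\boxtimes\cL$, where $\mathcal K$ is a geometrically non-trivial local system of rank one. Then $H^*_c(X,\cL)=0$.
\end{lem}
\begin{proof}
The direct image with compact support of $\alpha^*\cL$ to $H$ is constant with fibre $H^*_c(X,\cL)$. It is also $\mathcal K\otimes H_c^*(X,\cL)$.
\end{proof}

\section{Wild hypergeometric sheaves}

\subsection{Hypergeometric data and their sheaves}
Let $D=(\chi_1,\dots,\chi_n;\rho_1,\dots,\rho_m;c)$ be as in the introduction. On $\Gm^{n+m}$ put $t=c^{-1}\prod x_i/\prod y_j$, and define
$$\cG(D)=R^{n+m-1}t_!\cL_D .$$
Its geometric generic fibre is $V(D)$. The dual data $D^*$ is obtained by inverting all the characters and replacing $c$ by $(-1)^{n-m}c$. Up to a translation, $\cG(D)$ is the sheaf of Katz, and we use the following facts [K2, \S\S8.4--8.5].

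\begin{prop}\label{katz}\leavevmode
\begin{enumerate}
\item The sheaf $\cG(D)$ is lisse of rank $n$ on $\Gm$, geometrically irreducible, and pure of weight $n+m-1$. The other direct images vanish, and $Rt_!\cL_D\simeq Rt_*\cL_D$.
\item It is tame at $0$, with characters $\chi_i$. At $\infty$ it has a tame part of rank $m$ with characters $\rho_j$, and the remaining $n-m$ slopes equal $1/(n-m)$.
\item Its geometric isomorphism class determines $D$ up to the order of the $\chi_i$ and the order of the $\rho_j$.
\end{enumerate}
\end{prop}

The map $(x,y)\mapsto(-x,-y)$ identifies $\cL_{D^*}$ geometrically with $\cL_D^{-1}$. By (1), integration over its graph is a perfect pairing between $\cG(D)$ and $\cG(D^*)$. Thus \emph{the duality pairing on $V(D)\otimes V(D^*)$ is algebraic}.

Let $G^0(D)$ be the identity component of the geometric monodromy group. Suppose that $\cG(D)$ is not induced from a Kummer covering and that $p$ is large in terms of $n$. By [K2, Theorem 8.11.3], $D$ is then classical if $n-m$ is odd or $n\ge10$. For $m=0$, trivial $\chi_i$ and any odd $p$, the group $G^0(D)$ is $Sp_n$ for even $n$ and $SL_n$ for odd $n$ [K1, Theorem 11.1].

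\subsection{The reduced integral}
Extend the indices periodically modulo $n$. Put $\epsilon_j=1$ for $1\le j\le m$ and $\epsilon_j=0$ for $m<j\le n$. Define
$$
Y=\{\xi\in\Gm^n\mid 1-\epsilon_j\xi_j\neq0\text{ for all }j\},\qquad
\tau(\xi)=(-1)^n\prod_{j=1}^n\frac{\xi_j}{1-\epsilon_j\xi_j}.
$$
The fibres of $\tau$ are denoted by $Y_\tau$. For $i\in\mathbf Z$ put
$$
\cM_i=\prod_{j=1}^n\chi_{j-i}(\xi_j)\prod_{j=1}^m\rho_j^{-1}(1-\xi_j)\;
\psi\Bigl(\sum_{j=m+1}^n\xi_j\Bigr),
\qquad
\Gamma_i=\bigotimes_{j=1}^m g(\chi_{j-i}\rho_j^{-1}).
$$

\begin{prop}\label{red}
The complex $R\tau_!\cM_i$ has a single cohomology sheaf $\cV_i$, in degree $n-1$. Under $\tau=(-1)^nct$, an open immersion $Y\times\Gm^m\to\Gm^{n+m}$ induces an isomorphism
$$\cV_i\otimes\Gamma_i\simeq\cG(D).$$
Moreover $H^*_c(Y_\tau,\cM_i)\to H^*(Y_\tau,\cM_i)$ is an isomorphism for every $\tau$.
\end{prop}
\begin{proof}
Put $x_{j-i}=s_j\xi_j$ and $y_j=s_j(1-\xi_j)$ for $1\le j\le m$, and $x_{j-i}=\xi_j$ for $m<j\le n$. This identifies $Y\times\Gm^m$ with the open set where $x_{j-i}+y_j\ne0$ for all $1\le j\le m$. On this set
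$$\cL_D=\cM_i\cdot\prod_{j=1}^m\psi(s_j)\,(\chi_{j-i}\rho_j^{-1})(s_j).$$
Stratify the complement by the first $j$ with $x_{j-i}+y_j=0$. On such a stratum, scaling $(x_{j-i},y_j)$ preserves $t$ and multiplies $\cL_D$ by the non-trivial character $\chi_{j-i}\rho_j^{-1}$. By Lemma \ref{equiv} the complement contributes nothing, and the K\"unneth formula gives the first two assertions.

The perfect pairing between the fibres of $Rt_!\cL_D$ and $Rt_!\cL_D^{-1}$ restricts on the open set to the product of the pairings for $Y_\tau$ and for $\Gamma_i$. So the pairing for $Y_\tau$ is perfect, which is the last assertion.
\end{proof}

\section{Modifications of a free module}

We work over an algebraically closed field $K\supset k$. Let $P=\bigoplus_{j\in\mathbf Z}Ke_j$. With $ze_j=e_{j+n}$, it is a free module of rank $n$ over $R=K[z^{\pm}]$. The span of $e_a,\dots,e_b$ is denoted by $P[a,b]$. The \emph{left end} and \emph{right end} of a non-zero vector are the smallest and largest indices occurring in it.

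Define linear forms $\theta_j$ and $\eta_j$ on $P[-\infty,j]$ by
$$
\theta_j(e_h)=\epsilon_{h+1}\cdots\epsilon_j\quad(h\le j),\qquad
\eta_j(ae_j+u)=\theta_{j-1}(u)\quad(u\in P[-\infty,j-1]).
$$
Thus $\theta_j(e_j)=1$, and $\theta_j=\epsilon_j\theta_{j-1}$ on $P[-\infty,j-1]$.

Let $Q_N$ be the scheme of $R$-submodules $M\subset P$ of codimension $N$.

\begin{defn}
A point $M\in Q_N$ is \emph{generic} if for each $j$ it contains a vector $r_j$ with left end $j-N$, right end $j$, and $\theta_j(r_j)=1$.
\end{defn}

The span of such vectors has codimension $N$, so they form a basis of $M$. Comparing ends shows that $M\cap P[a-N,b]$ has basis $r_a,\dots,r_b$. Hence the $r_j$ are unique and $r_{j+n}=zr_j$.

The generic points form an open set. It is defined by the conditions that each $P[j-N+1,j]\to P/M$ be bijective and that $\theta_j$ be non-zero on $M\cap P[j-N,j]$.

On this open set, let $a_j$ be the coefficient of $e_j$ in $r_j$, and $b_j$ the coefficient of $e_j$ in $r_{j+N}$. Define
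$$
\cA_N=\prod_{j=1}^n\chi_j(b_j)\prod_{j=1}^m\rho_j^{-1}(a_j)\;
\psi\Bigl(\sum_{j=m+1}^n\eta_j(r_j)\Bigr),
$$
and extend it by zero to $Q_N$.

\begin{prop}\label{step}
Let $M\in Q_N$ be generic. The generic $M'\in Q_{N+1}$ contained in $M$ are parametrized by $\xi\in Y$ through
\begin{equation}\label{rec}
r'_j=(1-\epsilon_j\xi_j)\,r_j+\xi_j\,r_{j-1}.
\end{equation}
The element $z$ acts on $M/M'$ by $\tau(\xi)$. As $M$ and $\xi$ vary, $\cA_{N+1}=\cA_N\boxtimes\cM_{N+1}$.
\end{prop}
\begin{proof}
The vector $r'_j$ lies in $M\cap P[j-N-1,j]=Kr_j+Kr_{j-1}$. The condition $\theta_j(r'_j)=1$ gives the form \eqref{rec}, and the condition on the ends says that $\xi\in Y$. Conversely, for $\xi\in Y$ the vectors \eqref{rec} span a generic submodule.

In $M/M'$ we have $r_j=-\xi_j(1-\epsilon_j\xi_j)^{-1}r_{j-1}$, which gives the action of $z$. Finally,
$$b'_j=\xi_{j+N+1}b_j,\qquad a'_j=(1-\epsilon_j\xi_j)a_j,$$
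and $\eta_j(r'_j)=\eta_j(r_j)+\xi_j$ when $\epsilon_j=0$. These formulas give the last assertion.
\end{proof}

\section{A lemma for degenerate modifications}

\begin{lem}\label{van}
Let $M\in Q_N$ be non-generic and $\tau\in K^\times$. Let $\mathbf P$ be the projective space of all $M'\in Q_{N+1}$ with $(z-\tau)M\subset M'\subset M$. Then $H^*_c(\mathbf P,\cA_{N+1})=0$.
\end{lem}
\begin{proof}
We first choose a basis of $M$. Since $M$ contains $f(z)P$ for some non-zero polynomial $f$, every integer $j$ is the right end of a vector of $M$. Choose such a vector $v_j$ whose left end $\lambda(j)$ is as large as possible, with $v_{j+n}=zv_j$.

If $\lambda(h)=\lambda(j)$ with $h<j$, subtracting a multiple of $v_h$ from $v_j$ would increase its left end. So $\lambda$ is injective. Being periodic, it is bijective. By the maximality of $\lambda(b)$, a vector of $M\cap P[a,b]$ with right end $b$ can be moved into $P[a,b-1]$ by subtracting a multiple of $v_b$. Hence
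\begin{equation}\label{win}
M\cap P[a,b]\ \text{ has basis }\ \{v_j\mid j\le b,\ \lambda(j)\ge a\}.
\end{equation}
For $u\in M\cap P[a,b]$, the coefficient of $e_b$ depends only on the coefficient of $v_b$. The coefficient of $e_a$ depends only on that of $v_{\lambda^{-1}(a)}$.

We claim that the basis can be chosen so that one of the following holds for some $h$.
\begin{enumerate}
\item[(A)] $\theta_h(v_h)=0$.
\item[(B)] $\lambda(h)<\lambda(h-1)$, $\ \epsilon_h=0$ and $\theta_{h-1}(v_{h-1})\ne0$.
\end{enumerate}
If $\lambda$ is increasing, then $\lambda(j)=j-N$, and (A) holds because $M$ is not generic. Otherwise take $h$ with $\lambda(h)<\lambda(h-1)$. If $\theta_{h-1}(v_{h-1})=0$, we have (A) for $h-1$. If not, and $\epsilon_h=0$, we have (B). In the remaining case $\theta_h(v_{h-1})\ne0$. We then subtract a multiple of $v_{h-1}$ from $v_h$, periodically, to obtain (A). This does not change the ends of $v_h$.

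In each case we define $R$-linear automorphisms $g_s$ of $M$ which preserve all the spaces \eqref{win} and the forms $\theta_b$ on them. They will act on the generic points of $\mathbf P$ by $r'_j\mapsto g_sr'_j$.

\emph{Case} (A). Here $\epsilon_h=1$, since otherwise $\theta_h(v_h)$ would be the leading coefficient of $v_h$. For $s\in\Gm$ put $g_sv_j=sv_j$ if $j\equiv h \pmod n$, and $g_sv_j=v_j$ otherwise.

If $j\equiv h$ and $b\ge j$, then $\theta_b(v_j)=0$. If moreover $\epsilon_b=0$, then $b>j$, so $\eta_b(v_j)=\theta_{b-1}(v_j)=0$. Thus $g_s$ preserves the $\theta_b$ and the argument of $\psi$. It multiplies $a'_h$ and $b'_{\lambda(h)}$ by $s$, and fixes the other $a'_j$, $b'_j$. So it multiplies $\cA_{N+1}$ by $(\chi_{\lambda(h)}\rho_h^{-1})(s)$, which is non-trivial.

\emph{Case} (B). For $s\in\mathbf G_a$ put $g_sv_j=v_j+sv_{j-1}$ if $j\equiv h$, and $g_sv_j=v_j$ otherwise.

For $j\equiv h$, both ends of $v_{j-1}$ lie strictly between the ends of $v_j$. So $g_s$ preserves \eqref{win} and all the $a'_j$, $b'_j$. Since $\epsilon_j=0$, we have $\theta_b(v_{j-1})=0$ for $b\ge j$, and $\eta_b(v_{j-1})=0$ for $b>j$. Thus $g_s$ preserves the $\theta_b$, and it changes $\eta_b(r'_b)$ only for $b\equiv h$.

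As $\epsilon_h=0$, we have $a'_h=1$. Hence the coefficient of $v_h$ in $r'_h$ is a non-zero constant $\kappa$, independent of $M'$. Therefore $g_s$ multiplies $\cA_{N+1}$ by $\psi(\kappa\,\theta_{h-1}(v_{h-1})\,s)$, which is non-trivial.

In both cases Lemma \ref{equiv} applies to the set of generic points of $\mathbf P$.
\end{proof}

Let $\tilde Q_N$ be the scheme of chains $P=M_0\supset M_1\supset\cdots\supset M_N$ with $M_i\in Q_i$. Let $\pi:\tilde Q_N\to Q_N$ send a chain to $M_N$. Let $\boldsymbol\tau:\tilde Q_N\to\Gm^N$ record the eigenvalues of $z$ on the quotients $M_{i-1}/M_i$. The map $\tilde Q_{N+1}\to\tilde Q_N\times\Gm$ is a $\mathbf P^{n-1}$-bundle. By Proposition \ref{step}, the chains with all $M_i$ generic form an open set $Y^N$, on which $\pi^*\cA_N=\cM_1\boxtimes\cdots\boxtimes\cM_N$.

\begin{prop}\label{hecke}
The open immersion $Y^N\to\tilde Q_N$ induces an isomorphism
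$$
\cV_1\boxtimes\cdots\boxtimes\cV_N\,[-N(n-1)]\ \simeq\ R\boldsymbol\tau_!\,\pi^*\cA_N .
$$
\end{prop}
\begin{proof}
Push $\pi^*\cA_{N+1}$ forward to $\tilde Q_N\times\Gm$. The result vanishes where $M_N$ is non-generic, by Lemma \ref{van}. Elsewhere it is $\pi^*\cA_N\boxtimes\cV_{N+1}[1-n]$, by Proposition \ref{step}. Now use induction on $N$.
\end{proof}

\section{An algebraic cycle for the determinant}

Fix $\tau\in K^\times$. The module $M_\tau=(z-\tau)P\in Q_n$ is generic, with $r_j=e_j-\tau e_{j-n}$. Indeed $\theta_j(e_{j-n})=0$, because $m<n$.

The fibre $\bar Z=\pi^{-1}(M_\tau)$ is the flag variety of the $n$-dimensional space $P/M_\tau$. The sheaf $\pi^*\cA_n$ is constant on it. Put
$$Z=\bar Z\cap Y_\tau^n .$$
Explicitly, $Z$ consists of the $(\xi^{(1)},\dots,\xi^{(n)})\in Y_\tau^n$ for which $n$ steps of \eqref{rec} transform $e_j$ into $e_j-\tau e_{j-n}$ for all $j$.

By Proposition \ref{red}, each $\cV_i$ is geometrically isomorphic to one irreducible sheaf $\cV$. The isomorphism is unique up to a scalar. So it makes sense to call a form on $\cV_{1,\tau}\otimes\cdots\otimes\cV_{n,\tau}$ alternating.

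\begin{thm}\label{det}
For every $D$, $p$ and $\tau$, integration over $Z$ is a non-zero alternating form on $\cV_{1,\tau}\otimes\cdots\otimes\cV_{n,\tau}$. The determinant form on $V(D)^{\otimes n}$ is algebraic up to a Gauss space. For $m=0$ it is algebraic.
\end{thm}

We use Springer theory for $GL_N$ in the following form [Lu], [BM], [HS].
\begin{enumerate}
\item[(S1)] Let $\tilde G$ be the variety of pairs $(g,\text{a complete flag stable under }g)$. The direct image of $\Lambda$ under $\tilde G\to GL_N\times_{\Gm^N/\fS_N}\Gm^N$ is, up to shift, the intermediate extension of the constant sheaf on the regular semisimple locus. It is therefore $\fS_N$-equivariant.
\item[(S2)] If $g$ has a single eigenvalue and Jordan type $\mu$, the resulting action on the total cohomology of the fibre over $g$ is $\operatorname{Ind}_{\fS_\mu}^{\fS_N}1$. Hence the sign character occurs only when $g$ is scalar. In that case it occurs once, in the top degree.
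\end{enumerate}

\begin{proof}
Choosing a basis of $P/M$ gives a $GL_N$-torsor over $Q_N$. This torsor is an open subset of $GL_N\times(\mathbf A^N)^n$, the coordinates being the action of $z$ and the images of $e_1,\dots,e_n$. On it, $\tilde Q_N$ becomes the pull-back of $\tilde G$. So (S1) applies to
$$\tilde Q_N\to Q_N\times_{\Gm^N/\fS_N}\Gm^N .$$
The sheaf $\cA_N$ comes from $Q_N$. By the projection formula and Proposition \ref{hecke}, we obtain an $\fS_N$-equivariant structure on $\cV^{\boxtimes N}$. We call it the Springer structure.

The sheaf $\cV^{\boxtimes N}$ is irreducible. Hence the Springer structure differs from the permutation of tensor factors by a character $\omega_N$ of $\fS_N$.

Consider the stalk at $(\tau,\dots,\tau)$. By (S2), its sign part for the Springer structure is supported on those $M$ for which $z$ acts on $P/M$ by the scalar $\tau$. Such an $M$ contains $M_\tau$.

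For $N=n+1$ there is no such $M$, so the sign part vanishes. If $\omega_{n+1}$ were the sign character, this part would be $\operatorname{Sym}^{n+1}\cV_\tau\ne0$. Thus $\omega_{n+1}=1$.

Over the locus of distinct eigenvalues, the subgroup $\fS_n\subset\fS_{n+1}$ acts on chains without changing $M_n$ or $M_{n+1}$. So it fixes the last coordinate $\xi^{(n+1)}$ given by Proposition \ref{step}. Hence the Springer structure for $n+1$, restricted to $\fS_n$, is the Springer structure for $n$ times the identity of the last factor. It follows that $\omega_n=1$.

For $N=n$ the only such $M$ is $M_\tau$. The equivariant restriction map
$$
\cV_\tau^{\otimes n}=H_c^{n(n-1)}\bigl(\boldsymbol\tau^{-1}(\tau,\dots,\tau),\pi^*\cA_n\bigr)
\longrightarrow H^{n(n-1)}(\bar Z)\otimes(\cA_n)_{M_\tau}
$$
is therefore the projection onto the sign part. Since $\omega_n=1$, this part is $\bigwedge^n\cV_\tau$. By Proposition \ref{hecke}, every class on the left has a representative with compact support in $Y_\tau^n$. On such a class the restriction map is integration over $Z$. This proves the first assertion.

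Now take $\tau=(-1)^nct$ over $\overline{k(t)}$. Multiply $Z$ by the diagonal cycles which pair each $\Gamma_i$ with its dual. The product lies in $\prod_{i=1}^n(Y_\tau\times\Gm^m)\times\Gm^{nm}$. By Proposition \ref{red}, its closure gives a non-zero algebraic form on $V(D)^{\otimes n}\otimes\bigotimes_i\Gamma_i^\vee$, alternating in the first $n$ factors. For $m=0$ no Gauss space occurs.
\end{proof}

\section{Monodromy invariants}

\begin{lem}\label{twist}
Suppose that $\cG(D')\simeq\cG(D)\otimes L$ geometrically, with $L$ lisse of rank one on $\Gm$. Then, over $\overline{k(t)}$ and up to the order of the coordinates, the twisted variety of $D'$ is that of $D$ or of $D^*$. If $n>2$, it is that of $D$.
\end{lem}
\begin{proof}
The sheaf $L$ is tame at $0$. Suppose first that it is also tame at $\infty$. Then $L=\chi(t)$, where $\chi$ is a ratio of characters occurring in $D'$ and $D$. Multiplying all the characters of $D$ by $\chi$ replaces $\cL_D$ by $\cL_D\cdot\chi(ct)$. This does not change the twisted variety over $\overline{k(t)}$. By Proposition \ref{katz}(3), the new data is $D'$ up to order.

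Suppose next that $L$ has slope $s\ge1$ at $\infty$. At least $n-1$ slopes of $\cG(D)$ are less than $1$, and all $n$ are if $n-m\geq2$. These become $s$ after tensoring with $L$. But $\cG(D')$ has at most one slope $\ge1$. Hence $(n,m)=(2,1)$, and $L$ cancels the wild character of $\cG(D)$ at $\infty$. So $L\otimes\det\cG(D)$ is tame. In rank two we have $\cG(D)\otimes\det\cG(D)^{-1}\simeq\cG(D^*)$ geometrically, and the first case applies to $D^*$.
\end{proof}

\begin{prop}\label{inv}
Let $D_1,\dots,D_r$ be classical. Let $G$ be the geometric monodromy group of $\bigoplus_i\cG(D_i)$. The $G^0$-invariant forms on $\bigotimes_iV(D_i)$ are spanned by forms which are algebraic up to a Gauss space. If $m=0$ for all the $D_i$, they are algebraic.
\end{prop}
\begin{proof}
Put $\mathfrak g_i=\operatorname{Lie}G^0(D_i)$. The Lie algebra of $G$ maps onto each simple factor of $\bigoplus\mathfrak g_i$. By Goursat's lemma, the indices fall into classes such that $\operatorname{Lie}G$ is the direct sum of one diagonal for each class. It suffices to treat a single class.

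An isomorphism between Lie algebras in our list carries the standard representation to the standard representation or its dual. So for $i,j$ in the class, one of the spaces
$$\operatorname{Hom}_{G^0}(V(D_i),V(D_j)),\qquad \operatorname{Hom}_{G^0}(V(D_i^*),V(D_j))$$
is a line. The group $G$ acts on it by a character. By Lemma \ref{twist}, we may therefore assume that every factor is $V(D)$ or $V(D^*)$ for one $D$. These identifications of twisted varieties are defined over a finite extension of $k(t)$, so they commute with $G^0$.

If $G^0(D)$ is symplectic with $n\geq4$, or orthogonal, the same argument identifies the twisted variety of $D^*$ with that of $D$. The duality pairing then becomes the invariant bilinear form on $V(D)$.

By the first fundamental theorem of invariant theory [W], the invariant forms are in every case spanned by products of duality pairings and of determinants of $V(D)$ and $V(D^*)$. The pairings are algebraic by Section 2.1, and Theorem \ref{det} covers the determinants.
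\end{proof}

\section{Main Theorem}

\subsection{The generic fibre}
We use the Tate conjecture for abelian varieties over finite fields: every $l$-adic Tate class on such a variety is a linear combination of algebraic classes. By [M], it follows from the Hodge conjecture for complex abelian varieties of CM type, which is the main theorem of [O]. It implies the same statement for the product of an abelian variety with a power of $C$.

\begin{thm}\label{generic}
Let $D_1,\dots,D_r$ be classical and let $A$ be an abelian variety over $k$. Every Tate form on $V(D_1)\otimes\cdots\otimes V(D_r)\otimes H^*(A)$ over $k(t)$ is algebraic.
\end{thm}
\begin{proof}
Put $T=\bigotimes_iV(D_i)$, and let $\phi$ be a Tate form on $T\otimes H^d(A)$. It is invariant under $G^0$, which acts trivially on $H^d(A)$.

By Proposition \ref{inv}, the $G^0$-invariant forms on $T$ have a basis $\{\beta_\nu\}$ with the following property. For each $\nu$ there is a non-zero form $\gamma_\nu$ on a Gauss space $\Gamma^{(\nu)}\subset H^{e_\nu}(C^{e_\nu})$ such that $\beta_\nu\otimes\gamma_\nu$ is algebraic. Then we can write uniquely
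$$
\phi=\sum_\nu(\beta_\nu\otimes\gamma_\nu)\circ(1\otimes c_\nu),\qquad
c_\nu:H^d(A)\to\Gamma^{(\nu)} .
$$
Up to Tate twists, $\phi$ and the $\beta_\nu\otimes\gamma_\nu$ are invariant under an open subgroup of the Galois group. By uniqueness, so is each $c_\nu$. Thus $c_\nu$ is a Tate class on $A\times C^{e_\nu}$ over a finite field, and it is algebraic. Operation (c) of Section 1 shows that $\phi$ is algebraic.
\end{proof}

\begin{cor}
For odd $p$, the Tate conjecture holds in every degree for $K_{n_1}(c_1t)\times\cdots\times K_{n_r}(c_rt)$ over $k(t)$, for all $n_i\geq2$ and $c_i\in k^\times$.
\end{cor}
\begin{proof}
The cohomology of $K_n(ct)$ is the sum of $H_c^*(\Gm^{n-1})$ and the spaces $V(1,\dots,1;\,;b^nc)$ for $b\in\mathbf F_p^\times$. The latter are classical, and their weight equals their degree. On $H_c^*(\Gm^{n-1})$ the weight is less than the degree, except in the top degree, where the form is algebraic. So a Tate form vanishes on every K\"unneth component containing a torus factor below the top degree. On the other components Proposition \ref{inv} applies, with $m=0$.
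\end{proof}

\subsection{The closed fibres}
Let $n=2r+1\ge3$, and let all the $\chi_i$ be trivial. Take $m=0$ if $p=2$. Take $m=1$ and $\rho_1=\rho$ if $p\ne2$. Then $D^*=D$, and $\cM=\cM_i$ does not depend on $i$. The twisted variety in the introduction is $(Y_\tau,\cM)$ with $\tau=-a$.

For every $\tau\in k^\times$, the Frobenius eigenvalues on $\cV_\tau$ have the slopes $0,1,\dots,n-1$, each occurring once, where $q$ has slope $1$. For $p=2$ this is the theorem on Kloosterman sums in [Wa]. For $p\neq2$, Xu and Zhu [XZh] identify $\cV$, up to translation and normalization, with the standard representation of the Kloosterman sheaf for $SO_n$. They prove that it is ordinary at every closed point.

\begin{thm}\label{closed}
For every $\tau\in k^\times$, the Tate forms on $H^{n-1}_c(Y_\tau,\cM)$ make up one line, and they are algebraic. If $p=2$, the Tate conjecture holds for $K_n(a)$ for all $n\geq 2$ and $a\in k^\times$.
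\end{thm}
\begin{proof}
Put $E=H_c^{n-1}(Y_\tau,\cM)$ and $E'=H^{n-1}_c(Y_\tau,\cM^{-1})$. By Proposition \ref{red}, $E'$ is dual to $E$. It is the same construction for $\psi^{-1}$.

\emph{Step 1. An algebraic bivector.} There is a perfect algebraic pairing $\langle\,,\rangle$ on $E'$. For $p=2$ it is given by the diagonal. For $p\ne2$, restrict the duality pairing for $D=D^*$ to the open set of Proposition \ref{red}. This gives an algebraic form on $E'\otimes E'\otimes\Gamma^{\otimes2}$, where $\Gamma$ is a quadratic Gauss space. Frobenius acts on $\Gamma^{\otimes2}$ by $\pm q$. So this line is spanned by a divisor class on $C\times C$, by Tate's theorem [Ta], and we contract with that class.

The pairing is the fibre of a pairing on an irreducible sheaf of odd rank, so it is symmetric. Enlarge $k$ so that it is defined over $k$, and let $F$ be the Frobenius. Then $q^{-r}F$ is orthogonal, with the distinct slopes $-r,\dots,r$. Its eigenvalue of slope $0$ is its own inverse, hence $\pm1$. The other eigenvalues are not roots of unity.

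It follows that $E=E_0\oplus E_1$, where $E_0$ is the eigenline of slope $r$ and $E_1$ is the sum of the other eigenlines. The Tate forms on $E$ are exactly the forms which vanish on $E_1$.

The form $\langle Fv,w\rangle-\langle v,Fw\rangle$ on $E'$ is algebraic and alternating. Its kernel is the eigenline of slope $r$. Its Poincar\'e dual is therefore an algebraic class
$$
b\in\textstyle\bigwedge^2E_1\subset H^{2(n-1)}(Y_\tau^2,\cM\boxtimes\cM),
$$
which is non-degenerate on $E_1$. Regard $b^{\otimes r}$ as a compactly supported class on $Y_\tau^{n-1}$, using Proposition \ref{red}. By Theorem \ref{det},
$$\phi(v)=\int_Z v\otimes b^{\otimes r}\qquad(v\in E)$$
is non-zero on $E_0$ and zero on $E_1$. It remains to show that $\phi$ is algebraic.

\emph{Step 2. The contraction.} Let $\Omega'\subset\tilde Q_{n-1}$ be the smooth variety of chains whose eigenvalues all equal $\tau$ and whose last term is generic. It contains $Y_\tau^{n-1}$ as an open set. By Proposition \ref{hecke} for the inverse sheaf and Poincar\'e duality, restriction is an isomorphism
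$$H^*(\Omega',\pi^*\cA_{n-1})\simeq H^*(Y_\tau^{n-1},\cM^{\boxtimes(n-1)}).$$
Taking closures, $b^{\otimes r}$ extends to an algebraic class $b'$ on $\Omega'$. By the isomorphism, $b'$ is also the image of the compactly supported class $b^{\otimes r}$.

Let $\Omega\subset\tilde Q_n$ be the variety of chains whose eigenvalues all equal $\tau$, with $M_1$ and $M_n$ generic. For generic $M_1$, the map $e_j\mapsto r_j$ is an $R$-linear isomorphism $P\simeq M_1$. It carries $P[a,b]$ onto $M_1\cap P[a-1,b]$ and preserves the forms $\theta_j$. It therefore identifies $\Omega$ with $Y_\tau\times\Omega'$. The computation in Proposition \ref{step} identifies $\pi^*\cA_n$ with $\cM\boxtimes\pi^*\cA_{n-1}$.

The variety $Z'=\bar Z\cap\Omega$ is the inverse image of $Y_\tau$ under the projection of the flag variety to $\mathbf P^{n-1}$. So it is smooth, and $p_1:Z'\to Y_\tau$ is proper. We obtain
$$
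\phi(v)=\int_{Z'}p_1^*v\cup p_2^*b'=\int_{Y_\tau}v\cup p_{1*}p_2^*b'.
$$
Pull-back between smooth varieties and proper push-forward preserve algebraic classes. Hence $\phi$ is algebraic.

Finally let $p=2$. The cohomology of $K_n(a)$ is the sum of $H_c^*(\Gm^{n-1})$ and a Kloosterman space of degree $n-1$. The first summand has Tate forms only in the top degree. The second has odd degree when $n$ is even, and we have just treated it when $n$ is odd.
\end{proof}

\end{document}
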